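\documentclass{article}
\usepackage{amsmath,amssymb}

\def\proof{\noindent{\bf Proof: }}
\def\qed{\hfill\mbox{$\Box$}\medskip}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Trace}{\textsc{Trace}}
\newcommand{\Survey}{\textsc{Survey}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\title{Hex at Auction:\\ Beating the Exploration Path}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Suppose the cells of a Hex board of side $L$ are sold one at a time under
Richman's rules. A player with more than half the money can win, but how
soon? This amounts to asking how many cells of a critical percolation
configuration must be read to decide whether it has a crossing. The best
known answer has been $L^{7/4+o(1)}$, obtained by following an interface.
We show that this is not optimal: for some $c>0$, an average of
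$O(L^{7/4-c})$ cells suffices, and no cell need be read with probability
more than $O(L^{-1/4-c})$.
\end{abstract}

\section{Introduction}

One can ask two things about a game played at auction: who wins, and how
long it takes. In the games of David Richman, as analyzed by Lazarus,
Loeb, Propp and Ullman \cite{LLPU}, Blue and Red bid for each move, and
the higher bidder pays the other and moves. The two questions then have
the same kind of answer. The share of the money that Blue needs in order
to win, called the {\em Richman cost}, is the probability that he loses
when a fair coin assigns the moves. The share that he needs in order to
win within $t$ moves is the probability that, with the coin, he has not
won by then. When the positions are few enough to be listed, finding
these numbers is a problem about algorithms on graphs; see
\cite{LLPSU,KRSS,SF}. A board game has far too many positions for that.

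Hex has been the test case. Peres, Schramm, Sheffield and Wilson
\cite{PSSW} settled the first question for it: the cost of a position is
the probability that Red wins when the empty cells are colored at random.
They also showed that both players want the same cell, one most likely to
be pivotal. With the coin, a game therefore consists of reading a random
coloring, one cell at a time, until a crossing appears.

This turns the second question into one about percolation. In what order
should the cells be read, and how many will be needed? Using an inequality
of O'Donnell and Servedio \cite{OS}, the authors of \cite{PSSW} proved
that every order needs at least $L^{3/2+o(1)}$ cells on average. Their
simulations suggested that an exponent between $1.5$ and $1.6$ can be
attained. However, the best order that could be analyzed was the
{\em exploration path}, which starts in a corner and follows the boundary
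between blue and red. It reads $L^{7/4+o(1)}$ cells, by a theorem of
Smirnov and Werner \cite{SW}. Schramm and Steif \cite{SS} gave a
randomized version that reads no cell with probability more than
$L^{-1/4+o(1)}$. The book \cite{GS} discusses the gap between these
bounds. As far as we know, neither upper bound has been improved.

Here is the game we study. In each round an empty cell is announced as
the lot. The players bid, and the higher bidder pays the other and chooses
the color of the lot. The order of sale has no effect on the Richman cost,
but it governs the length of the game. We prove the following, for an
absolute constant $c>0$.
\begin{itemize}
\item There is an order of sale that ends the game after $O(L^{7/4-c})$
rounds on average when the colors are settled by a coin. A randomized
order sells each given cell with probability $O(L^{-1/4-c})$.
\item With that order, a player whose share is $1/2+\delta$ can force a
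win within $O(L^{7/4-c}/\delta)$ rounds, however ties are broken, and
without knowing how much money the opponent has.
\end{itemize}
We do not bound the length of the game in which the winner of the bid
also picks the cell; Section~\ref{free} returns to that problem.

The idea is that the exploration path wastes time. Now and then it goes
almost all the way around a region and slips inside through a narrow
opening. It must come out through the same opening, and a look at the
opening often shows exactly where. The tour of the inside can then be
omitted. Such traps are rare, but looking is much cheaper than touring,
and we look only when the path is already trapped. Traps occur on all
scales, so the savings compound into a power of~$L$.

Compounding rare shortcuts over many scales is the strategy that Damron,
Hanson and Sosoe \cite{DHS} used to show that the shortest crossing is
much shorter than the lowest one. Our shortcuts are of a different kind,
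since they must be recognized without reading the part that they bypass.
We also rely on Kesten's separation of arms \cite{Kesten,Nolin}, and on
conditioning along interfaces in the manner of Garban, Pete and Schramm
\cite{GPS}.

\section{The Cost of a Quick Win}

The cells are the points of $\mathbb{Z}^2$, and two are adjacent when they
differ by $\pm(1,0)$, $\pm(0,1)$ or $\pm(1,-1)$. Distances are measured in
the maximum norm. The board is $[0,L]^2$. Blue tries to join its left and
right sides, and Red its top and bottom. A full coloring has exactly one
winner. Probabilities refer to the coloring by independent fair coins,
which Blue wins with probability $1/2$.

A {\em schedule} names the next lot as a function of the colors so far,
and stops when one player has connected. Let $\tau$ be the number of cells
that it names on a random coloring. Any procedure that reads cells and
always identifies the winner gives a schedule, because the cells that it
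has read must include a winning chain. (Otherwise the unread cells could
be colored so as to refute it.)

\begin{theorem}\label{main}
There are constants $c>0$ and $C$ with the following property. For every
$L\ge1$ there is a random schedule, independent of the coloring, that
names each given cell with probability at most $CL^{-1/4-c}$. In
particular, some fixed schedule has $\E\tau=O(L^{7/4-c})$.
\end{theorem}

The proof occupies the next three sections. First we translate the theorem
into the language of bidding.

\begin{theorem}\label{game}
Fix a schedule and a number of rounds $t$, and put
$$R_t=\tfrac12+\Pr(\tau>t\mbox{ and Blue wins the full coloring}).$$
If Blue's share exceeds $R_t$, he can force a win within $t$ rounds,
whatever the tiebreaks and without knowing Red's money. If his share is
less than $R_t$, he cannot force such a win.
\end{theorem}
\proof
The positions reached in at most $t$ rounds form a binary tree. Award to
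Red every leaf at which Blue has not connected. This is a Richman game on
an acyclic digraph. Each vertex other than a leaf has two successors, so
its cost is their average. The cost of the root is thus the probability
that Blue has not connected after $t$ coin tosses, which is $R_t$. Now
apply Theorem~6 and Corollary~5 of \cite{LLPU}.
\qed

The same holds with the colors exchanged, so Markov's inequality gives the
second fact stated in the introduction.

\begin{cor}
There is a schedule under which, for every $\delta>0$, a player with a
share of at least $1/2+\delta$ can force a win within
$O(L^{7/4-c}/\delta)$ rounds. \qed
\end{cor}

\section{Strands and Shortcuts}

Joining adjacent cells by segments triangulates the plane. Call an edge
{\em mixed} if its ends have different colors. In each triangle that has
mixed edges, join their two midpoints, and orient the new segment so that
blue is on its left. These segments fit together into disjoint simple
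curves, the {\em interfaces}. A lattice path meets an interface only at
the midpoint of a mixed edge. The cells along either side of an interface
form a connected set of one color.

A {\em box} is a closed axis-parallel square with corners in
$\mathbb{Z}^2$; its {\em radius} is half its side. A {\em strand} of a box
$Q$ is an arc of an interface that runs through the interior of $Q$ from
one point of $\partial Q$, its {\em entrance}, to another, its {\em exit}.
The strands cut $Q$ into {\em faces}. A walk around the rim of a face
never changes color, so the cells of $\partial Q$ in one face have a
single color and are joined in that color within $Q$. Each strand has a
blue face on its left and a red face on its right. Since each strand
separates $Q$, two different strands cannot share both faces.

The {\em diagram} of $Q$ consists of the colors on $\partial Q$ and the
pairing of entrances with exits. It tells us which strands share a face,
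and which cells of $\partial Q$ are joined within $Q$.

Let $K$ be a large multiple of $100$, to be fixed later. For $k\ge1$, the
boxes of {\em level} $k$ are those of side $K^k$ with corners in
$K^k\mathbb{Z}^2$. A box $Q$ of level $k\ge2$ is divided into $K^2$ boxes
of level $k-1$, its {\em tiles}. Take coordinates in which
$Q=[-50,50]^2$, so that the unit of length is $u=K^k/100$. We name four
parts of $Q$:
\begin{itemize}
\item the {\em core} $S=[-5,5]^2$, which holds one hundredth of the tiles;
\item the {\em gate} $Z$, the tile whose lower left corner is $(0,-24)$;
\item the box $H$ of radius $8u$ concentric with $Z$, which misses $S$;
\item the inner box $Q^-=[-40,40]^2$.
\end{itemize}

We define two procedures together. $\Trace(Q,e)$ finds the exit of the
strand $\sigma$ of $Q$ whose entrance is $e$. $\Survey(Q)$ finds the
diagram of $Q$, by reading $\partial Q$ and calling $\Trace(Q,e)$ for
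every entrance $e$. Both read only cells of $Q$.

At level $1$, \Trace\ reads the whole box. At a higher level it follows
$\sigma$ from tile to tile by calling \Trace\ on the tiles, and it records
the points at which $\sigma$ passes between them. When $\sigma$ first
arrives at $\partial S$, the procedure pauses and does the following.
\begin{enumerate}
\item[{\bf (1)}] It asks whether some piece of $\sigma$ followed so far,
with both ends on $\partial Z$ and closed up by a segment in $Z$, has
nonzero winding number about $S$. If so, it {\em raises the alarm} and
calls $\Survey(Z)$.
\item[{\bf (2)}] If the alarm was raised, it looks for a {\em shortcut}.
Call a strand of $Z$ {\em used} if $\sigma$ has already run along it. A
shortcut is an unused strand of $Z$ that shares its red face with a used
strand and its blue face with a used strand. If there is one, the
procedure jumps to its exit.
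\end{enumerate}
It then resumes following from tile to tile, with no further pause. The
recorded points determine the winding numbers in {\bf (1)}, because tiles
are convex and $\sigma$ has not yet entered $S$.

\begin{lemma}\label{jump}
Suppose that a shortcut $\gamma$ exists when $\sigma$ first arrives at
$\partial S$. Then the alarm is raised. Moreover $\sigma$ later runs along
$\gamma$, and it does not meet $S$ after that.
\end{lemma}
\proof
Let $\alpha$ and $\beta$ be used strands that share with $\gamma$ its red
and its blue face, respectively. They are different, since $\gamma$ cannot
share both faces with one strand. Suppose $\alpha$ was used first; the
other case is symmetric.

Draw a closed curve $\Lambda$ as follows. Start in the red face of
$\alpha$, and run just to the right of $\sigma$ until beside $\beta$.
Cross $\beta$ into its blue face, and go within that face to $\gamma$.
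Cross $\gamma$, and return to the start within the red face. The curve
$\Lambda$ lies in the interior of $Q$ and misses $S$. It crosses $\sigma$
once on $\beta$, once on $\gamma$ if $\gamma$ is part of $\sigma$, and
nowhere else.

Let a point move along $\sigma$. The winding number of $\Lambda$ about it
is $0$ at both ends, and changes by $\pm1$ at each crossing. So there are
two crossings, and $\gamma$ is part of $\sigma$. Being unused, $\gamma$
comes after the first arrival at $S$. The winding number is therefore
nonzero at that arrival, and hence on all of $S$. It is zero after the
crossing on $\gamma$, so $\sigma$ does not return to $S$. Finally,
$\Lambda$ can be deformed, without meeting $S$, into the piece of $\sigma$
from $\alpha$ to $\beta$ closed up in $Z$. So the alarm is raised.
\qed

By induction on the level, both procedures give correct answers. The next
lemma will show that alarms are rare.

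\begin{lemma}\label{alarm}
If the alarm is raised, then six disjoint arcs of $\sigma$ cross from $Z$
to $\partial H$.
\end{lemma}
\proof
The loop that raises the alarm cannot lie in $H$, which is convex and
misses $S$. After reaching $S$, the strand must cross this loop to get to
$\partial Q$, and it can do so only in $Z$. So it visits, in order,
$\partial Q$, $Z$, the outside of $H$, $Z$, $S$, $Z$ and $\partial Q$.
\qed

We now describe a configuration that guarantees a jump. Say that $Q$ is
{\em sealed} if $Z$ contains mixed edges $x,y,z$ with these properties.
\begin{itemize}
\item The red ends of $x$ and $z$ are joined by a red path in $Z$, and the
blue ends of $y$ and $z$ are joined by a blue path in $Z$.
\item Some closed lattice walk $\Lambda_0$ winds once clockwise about $S$
and changes color exactly twice: from red to blue along $y$, and from blue
to red along $z$.
\item Some closed lattice walk $\Lambda_1$ has nonzero winding number
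about $S$ and changes color exactly twice, along $x$ and along $z$.
\end{itemize}
Both walks are required to lie in the interior of $Q$ and to miss $S$.
Thus whether $Q$ is sealed does not depend on the colors in its core.

\begin{lemma}\label{sealed}
If $Q$ is sealed, then $\Trace(Q,e)$ never calls \Trace\ on a tile of the
core, whatever the entrance $e$.
\end{lemma}
\proof
Suppose the strand $\sigma$ meets $S$, and let a point move along it. The
winding number of $\Lambda_0$ about the point is $0$ at both ends and $-1$
in $S$. Since blue is on the left of $\sigma$, this number falls by $1$ on
crossing $y$ and rises by $1$ on crossing $z$. It changes nowhere else. So
$\sigma$ crosses $y$ before it first meets $S$, and crosses $z$ after it
last does so. The winding number of $\Lambda_1$ then shows that $\sigma$
also crosses $x$ before it meets $S$.

At the first arrival at $S$, therefore, the strands of $Z$ through $x$ and
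$y$ are used, and the strand through $z$ is a shortcut. By
Lemma~\ref{jump} the procedure jumps, and whichever shortcut it takes, it
passes over every visit to $S$.
\qed

\section{How Often a Box Is Sealed}

For $R>r\ge10$, let $\pi_j(r,R)$ be the probability that the annulus
between concentric boxes of radii $r$ and $R$ is crossed by $j$ disjoint
one-colored paths of alternating colors, called {\em arms}. Let
$\pi_j^+(r,R)$ be the same for a half-annulus cut off by a lattice line.
Both are $1$ if $R\le r$. An interface crossing an annulus gives two arms,
and six disjoint crossings give six. Two disjoint crossings of a
half-annulus give three.

We use four standard facts.

\medskip\noindent{\bf (A) Exponents} \cite{SW,Nolin}.
For every $\eta>0$ there is a constant $C$ such that, for $R\ge r\ge10$,
$$C^{-1}(r/R)^{\xi+\eta}\le\pi(r,R)\le C(r/R)^{\xi-\eta},$$
where $\xi=\frac14,\ \frac{35}{12},\ \frac13,\ 2$ for
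$\pi=\pi_2,\ \pi_6,\ \pi_1^+,\ \pi_3^+$, respectively. Also, for
$r\le s\le R$, the quantities $\pi_2(r,s)\pi_2(s,R)$ and $\pi_2(r,R)$
agree up to a constant factor.

\medskip\noindent{\bf (B) Prescribed ends} \cite{Kesten},
\cite[Section 4]{Nolin}.
Let $j$ be $2$ or $6$. Choose $j$ disjoint rectangles that cross from
radius $r$ to radius $2r$, and $j$ more that cross from $R/2$ to $R$, with
fixed proportions and numbered in the same cyclic order. If $r$ is large
and $R\ge16r$, then with probability at least a constant times
$\pi_j(r,R)$ there are $j$ alternating arms such that, outside the middle
annulus of radii $2r$ and $R/2$, the $i$th arm stays in the two rectangles
numbered $i$.

\medskip\noindent{\bf (C) Corridors} \cite[Section 4]{Nolin}.
A {\em corridor} is a chain of overlapping rectangles. By the
Russo--Seymour--Welsh theorem and Harris's inequality, a connected set of
a given color runs along it with probability bounded below in terms of its
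shape. Now let $U_0,U_+,U_-$ be disjoint sets of cells. Suppose $A_+$ and
$B_+$ are increasing in blue and depend on $U_0\cup U_+$ and on $U_+$,
respectively. Suppose $A_-$ and $B_-$ are increasing in red and depend on
$U_0\cup U_-$ and on $U_-$. Then
$$\Pr(A_+\cap A_-\cap B_+\cap B_-)\ge\Pr(A_+\cap A_-)\Pr(B_+)\Pr(B_-).$$
Hence the arms in {\bf (B)} can be prolonged along corridors at the cost
of a constant factor, provided that the corridors avoid the middle annulus
and that blue corridors and rectangles avoid red ones.

\medskip\noindent{\bf (D) Reimer's inequality} \cite{Reimer}.
If $E\circ X$ is the event that $E$ and $X$ are witnessed by disjoint sets
of cells, then $\Pr(E\circ X)\le\Pr(E)\Pr(X)$.

\medskip
Let $B$ be a box of level at least $2$, with side $R$. Its {\em frame} is
the closed region between $\partial B$ and $\partial B^-$. To
{\em explore} the frame, read $\partial B$. Then, from the midpoint of
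each mixed edge of $\partial B$, follow the interface into the frame,
forward or backward as necessary, until it returns to $\partial B$ or
reaches $\partial B^-$. The points of $\partial B^-$ reached in this way
are the {\em tips}. Say that $B$ is {\em spaced} if any two tips are at
least $\epsilon R$ apart. This depends only on the colors in the frame.

\begin{lemma}\label{spaced}
The probability that $B$ is not spaced tends to $0$ with $\epsilon$,
uniformly in $R\ge10/\epsilon$.
\end{lemma}
\proof
A tip within $\epsilon^{1/4}R$ of a corner of $B^-$ gives two arms from
that radius to radius $R/10$, and the probability of this tends to $0$.
Cover the rest of $\partial B^-$ by $O(1/\epsilon)$ intervals of length
$2\epsilon R$, so that any two points within $\epsilon R$ lie in a common
interval. Two tips in one interval give three arms in a half-annulus with
radii of order $\epsilon R$ and $\epsilon^{1/4}R$. By {\bf (A)}, the total
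probability is $O(\epsilon^{-1}(\epsilon^{3/4})^{1.9})$, which also tends
to $0$.
\qed

Now fix a box $Q$ of some level, and a box $P\subseteq Q$ of the same or a
lower level. Let $A$ be the event that some strand of $Q$ meets $P$. It
does not depend on the colors in the interior of $P$. If $P$ lies in the
interior of $Q$, then $A$ holds exactly when $P$ is joined to $\partial Q$
both by a blue path and by a red path. (If no strand meets $P$, then $P$
lies in one face, and that face has only one color on $\partial Q$.)

For a box $B$ between $P$ and $Q$, let $\F_B$ be the information obtained
by reading all cells outside the interior of $B$ and exploring its frame.

\begin{lemma}\label{seal}
Suppose $K$ is large enough in terms of $\epsilon$, and $P$ lies in the
core of $B\subseteq Q$. On the event that $B$ is spaced,
$$\Pr(A\mbox{ holds and }B\mbox{ is sealed}\mid\F_B)\ \ge\
K^{-3}\Pr(A\mid\F_B).$$
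\end{lemma}

\begin{figure}[htb]
\caption{The corridors of Lemma~\ref{seal}, and the gate enlarged. Thick
lines are blue and thin lines are red.}
\label{picture}
\setlength{\unitlength}{.065cm}
\begin{center}
\begin{picture}(170,104)(-50,-50)
\put(-50,-50){\framebox(100,100){}}
\put(-40,-40){\dashbox{2}(80,80){}}
\put(-5,-5){\dashbox{1}(10,10){$S$}}
\put(-8,-32){\dashbox{1}(16,16){$H$}}
\put(-45,45){\makebox(0,0){$B$}}
\put(-34,35){\makebox(0,0){$B^-$}}
\put(-3,-16){\line(0,1){3}}
\put(3,-16){\line(0,1){3}}
\put(-15,-13){\line(1,0){12}}
\put(3,-13){\line(1,0){12}}
\put(-15,-13){\line(0,1){28}}
\put(15,-13){\line(0,1){28}}
\put(-15,15){\line(1,0){30}}
\put(0,5){\line(0,1){10}}
\put(0,-36){\line(0,1){4}}
\put(70,-20){\dashbox{1}(40,40){}}
\put(86,-28){\line(0,1){56}}
\put(102,-20){\line(0,1){48}}
\put(115,0){\makebox(0,0){$Z$}}
\put(78,32){\makebox(0,0){$w_1$}}
\put(86,32){\makebox(0,0){$w_2$}}
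\put(94,32){\makebox(0,0){$w_3$}}
\put(102,32){\makebox(0,0){$w_4$}}
\linethickness{1.6pt}
\put(78,-20){\line(0,1){48}}
\put(94,-28){\line(0,1){56}}
\put(-25,-24){\line(1,0){17}}
\put(8,-24){\line(1,0){17}}
\put(-25,-24){\line(0,1){49}}
\put(25,-24){\line(0,1){49}}
\put(-25,25){\line(1,0){50}}
\put(0,25){\line(0,1){11}}
\put(0,-16){\line(0,1){11}}
\end{picture}
\end{center}
\end{figure}

\proof
Let $R$ be the side of $B$, let $\rho=R/K$ and $u=R/100$, and let $r$ be
the radius of $P$. No cell interior to $B^-$ has been read, so
\begin{equation}\label{upper}
\Pr(A\mid\F_B)\le\pi_2(r,2u).
\end{equation}
We may assume that some strand of $Q$ reaches $B^-$, since otherwise $A$
is impossible. Follow it from its entrance until it first does so, at a
tip $p$. All the cells beside this piece have been read, so $p$ can be
chosen using only $\F_B$.

The explored arcs cut the frame into regions. Consider the region on the
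left of the arc that ends at $p$. Its boundary consists of a stretch of
$\partial B^-$ from $p$ to the next tip, together with explored arcs and
stretches of $\partial B$ that have no mixed edge. A walk along this
second part of the boundary never changes color. So the cells already read
in the region form a connected blue set, and this set is joined in blue to
$\partial Q$. Likewise, the cells already read in the region on the right
form a connected red set, joined in red to $\partial Q$. In particular the
two regions are different. Since $B$ is spaced, each borders
$\partial B^-$ for a distance of at least $\epsilon R$ from $p$.

Given $\F_B$, we may color the unread cells according to an independent
random coloring $\omega$ of the whole plane. Let $E$ be the event that
$\omega$ contains the following paths. We use the coordinates of $B$ and
suppress the offset of $H$ by half a tile; see Figure~\ref{picture}.
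\begin{enumerate}
\item[(i)] Four {\em walls} $w_1,\dots,w_4$. These are top-to-bottom
crossings of four disjoint vertical strips of $Z$, colored from left to
right blue, red, blue, red.
\item[(ii)] Six arms about the center of $Z$, from radius $2\rho$ to
$\partial H$. In clockwise order, their inner ends are joined to the upper
ends of $w_1,w_2,w_3,w_4$ and the lower ends of $w_3,w_2$. The joining
corridors avoid the horizontal middle third $M$ of $Z$. In the same order,
the outer ends are at $(-8,-24)$, $(-3,-16)$, $(0,-16)$, $(3,-16)$,
$(8,-24)$, $(0,-32)$.
\item[(iii)] A red loop from $(-3,-16)$ to $(3,-16)$, going clockwise
around the rectangle $[-15,15]\times[-13,15]$, and a blue loop from
$(-8,-24)$ to $(8,-24)$, going around $[-25,25]\times[-24,25]$.
\item[(iv)] Two arms from $\partial P$ to radius $2u$ about its center.
The blue one ends at the bottom and is joined to $(0,-16)$. The red one
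ends at the top and is joined to the top of the red loop.
\item[(v)] A blue corridor from the top of the blue loop, and a red one
from $(0,-32)$, leading to $p$ through the ring between radii $35u$ and
$40u$. The blue corridor leaves $B^-$ into the blue region at distance
$\epsilon R/10$ from $p$, and circles $p$ at that distance until it is
back at $\partial B^-$. The red corridor leaves into the red region at
distance $3\epsilon R/10$, and circles $p$ in the opposite sense.
\end{enumerate}
The blue and red corridors can be taken disjoint. Those near the gate have
fixed shapes on the scale $\rho$. The others, on the scale $R$, can be
taken from a finite list of shapes that depends only on $\epsilon$. By
{\bf (B)} and {\bf (C)},
\begin{equation}\label{lower}
\Pr(E)\ge c_\epsilon\,\pi_6(2\rho,8u)\,\pi_2(r,2u),
\end{equation}
where $c_\epsilon>0$ does not depend on $K$.

The event $E$ implies $A$. Indeed, the blue path in (v) must cross the arc
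that ends at $p$, so it meets a cell that has already been read. The first
such cell lies in the blue region, and so is joined in blue to
$\partial Q$. In the other direction the path is joined to $P$, by way of
the blue loop, $w_3$ and (iv). The same argument applies to red, by way of
$w_2$ and the red loop.

To seal $B$ we also need the clusters of neighboring walls to touch. Let
$X$ be the event that $M$ has a top-to-bottom crossing of either color. It
fails whenever $M$ has left-to-right crossings of both colors, so
$\Pr(X)\le1-c_0$ for an absolute constant $c_0>0$. By {\bf (D)},
\begin{equation}\label{reimer}
\Pr\bigl(E\setminus(E\circ X)\bigr)\ge c_0\Pr(E).
\end{equation}
Suppose this last event occurs, and fix paths that witness $E$. Among
them, only the walls enter $M$. So every one-colored top-to-bottom
crossing of $M$ meets a wall. Hence the only clusters of $Z$ that join its
top to its bottom are the clusters $C_1,\dots,C_4$ of the four walls.
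Such clusters are ordered from left to right, and consecutive ones lie on
the two sides of a common strand. We may therefore choose mixed edges $x$
between $C_1$ and $C_2$, $z$ between $C_2$ and $C_3$, and $y$ between
$C_3$ and $C_4$.

The red ends of $x$ and $z$ lie in $C_2$, and the blue ends of $y$ and $z$
lie in $C_3$. Let $\Lambda_0$ go from $C_2$ around the red loop to $C_4$,
along $y$ into $C_3$, and along $z$ back into $C_2$. Let $\Lambda_1$ go
from $C_1$ around the blue loop to $C_3$, along $z$ into $C_2$, and along
$x$ back into $C_1$. Apart from the two loops, these walks stay in $H$, so
each winds once clockwise about $S$. They lie in the interior of $B^-$,
where the coloring agrees with $\omega$. Thus $B$ is sealed.

By (\ref{upper}), (\ref{lower}) and (\ref{reimer}), the lemma holds with
$c_0c_\epsilon\pi_6(2\rho,8u)$ in place of $K^{-3}$. Since
$8u/(2\rho)=K/25$ and $35/12<3$, fact {\bf (A)} shows that this is at
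least $K^{-3}$ for large $K$.
\qed

Let $B_1\supset\dots\supset B_n$ be those boxes of the various levels that
lie in $Q$ and have $P$ in their core. Let $U(P)$ be the event that $A$
holds and none of the $B_i$ is sealed. Like $A$, this event does not
depend on the colors in the interior of $P$.

\begin{lemma}\label{product}
There is an absolute choice of $\epsilon$ for which the following holds
for all large $K$. If $P$ has radius $r$ and its center is at distance $d$
from $\partial Q$, then
$$\Pr(U(P))\le2\,(1-K^{-3})^{n/2}\,\pi_2(r,d).$$
\end{lemma}
\proof
The event $A$ gives two arms from radius $r$ to radius $d$ about the
center of $P$, so we may assume $n\ge1$. Let $u_i$ be the unit of length
of $B_i$. The frame of $B_i$ lies between radii $35u_i$ and $55u_i$ about
the center of $P$.

Fix a set $I$ of indices. Remove from the annulus of radii $r$ and $d$ the
rings of radii $34u_i$ and $56u_i$, for $i\in I$. The arms cross each of
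the remaining annuli, and these are disjoint from one another and from the
frames indexed by $I$. By independence and {\bf (A)},
$$\Pr(A\mbox{ holds and no }B_i\mbox{ with }i\in I\mbox{ is spaced})
\le(C_1\phi)^{|I|}\,\pi_2(r,d).$$
Here $C_1$ is absolute, and $\phi$ bounds the probability that a box is
not spaced. By Lemma~\ref{spaced}, we can fix $\epsilon$ so that
$C_1\phi\le1/16$ for all large $K$. Summing over $I$ of size
$\lceil n/2\rceil$, we find that the probability that $A$ holds and at
least half of the $B_i$ are not spaced is at most $2^{-n}\pi_2(r,d)$.

Now condition on $A$, and reveal $\F_{B_1}\subset\F_{B_2}\subset\cdots$ in
turn. Whether $B_i$ is spaced is determined by $\F_{B_i}$. Whether it is
sealed is determined by $\F_{B_{i+1}}$ when $i<n$, because $B_{i+1}$ lies
in its core. By Lemma~\ref{seal}, each spaced box is sealed with
conditional probability at least $K^{-3}$. So the conditional probability
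that at least half of the $B_i$ are spaced and none is sealed is at most
$(1-K^{-3})^{n/2}$. Multiply this by $\Pr(A)\le\pi_2(r,d)$ and add the
previous bound.
\qed

\section{Counting the Lots}

Let $N_k$ be the expected number of distinct cells that \Survey\ reads on
a box of level $k$.

\begin{theorem}\label{survey}
If $K$ is large enough, there is a constant $c>0$ such that
$N_k=O(K^{k(7/4-c)})$.
\end{theorem}
\proof
Until $K$ is fixed, $C$ denotes constants that do not depend on it. Let
$Q$ have level $k$, and write $\pi(j,k)$ for $\pi_2(K^j/2,K^k/2)$.

We first sum Lemma~\ref{product} over the boxes $P\subseteq Q$ of level
$j$. Choose $P$ uniformly among them. By {\bf (A)},
$$\pi_2(K^j/2,d)\le C\,(K^k/d)^{1/3}\,\pi(j,k),$$
and $(K^k/d)^{2/3}$ has bounded mean. The positions of $P$ and its
ancestors within their parents are independent and uniform. So $n$ is
binomial with parameters $k-j$ and $1/100$, and $(1-K^{-3})^n$ has mean
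$(1-K^{-3}/100)^{k-j}$. The Cauchy--Schwarz inequality now gives
\begin{equation}\label{sum}
\sum_{P\text{ of level }j}\Pr(U(P))\le C\,K^{2(k-j)}\,\pi(j,k)\,q^{k-j},
\qquad q=1-\frac{K^{-3}}{200}.
\end{equation}

Run $\Survey(Q)$. Say that a call of \Trace\ is {\em direct} if it is made
by $\Survey(Q)$ itself, or is one of the tile-to-tile steps of a direct
call. Direct calls follow strands of $Q$. By Lemma~\ref{sealed}, a box $P$
receives a direct call only if $U(P)$ holds.

Every cell that is read is of one of three kinds. It lies on $\partial Q$,
or it lies in a box of level $1$ that receives a direct call, or it is
read in surveying the gate $Z$ of a box $P$ in which a direct call raised
the alarm.

Consider the third kind, with $P$ of level $j\ge2$. By Lemma~\ref{alarm},
the alarm requires six arms about the center of $Z$, from radius $K^{j-1}$
to $\partial H$. These arms, the event $U(P)$, and the number of cells
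read by $\Survey(Z)$ depend on three disjoint sets of cells. By {\bf (A)},
the expected contribution of $P$ is at most
$\Pr(U(P))\cdot CK^{-2.9}\cdot N_{j-1}$. Thus (\ref{sum}) gives
$$N_k\le4K^k+CK^{2k}\pi(1,k)\,q^{k-1}
+CK^{-2.9}\sum_{j=2}^kK^{2(k-j)}\,\pi(j,k)\,q^{k-j}N_{j-1}.$$

Put $a_k=K^{2k}\pi(1,k)$ and $n_k=N_k/a_k$. By {\bf (A)} we have
$4K^k\le Ca_kq^k$ and
$$K^{2(k-j)}\,\pi(j,k)\,a_{j-1}\le\frac{C\,a_k}{K^2\,\pi(j-1,j)}
\le CK^{-5/3}a_k .$$
Since $2.9+5/3>4$, it follows for large $K$ that
$$n_k\le Cq^k+K^{-4}\sum_{j=2}^kq^{k-j}n_{j-1}.$$
Dividing by $q^k$ and using induction on $k$, we obtain
$n_k\le C(q+K^{-4})^k$.

Here is the comparison on which the proof rests: at each level the
shortcuts save a fraction of order at least $K^{-3}$, while the alarms add
at most $K^{-4}$. Fix $K>200$ large enough for all the estimates above.
Then $q+K^{-4}=K^{-2c}$ for some $c>0$. By {\bf (A)},
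$a_k=O(K^{k(7/4+c)})$, and the theorem follows.
\qed

It remains to handle a board of any size and to spread the reading evenly
over it. As in \cite{SS}, we start from a random place.

\medskip
\noindent{\bf Proof of Theorem~\ref{main}:}
Let $c\le1/20$ be as in Theorem~\ref{survey}. Constants may now depend on
$K$. Choose a column $\ell$ of the board uniformly at random.
Independently, translate the boxes of all levels by a vector chosen
uniformly from $\{0,\dots,K^k-1\}^2$, where $K^k>L$.

Let $\Gamma$ be the union of $\ell$ and the boundary of the board.
Consider those boxes of the various levels that lie in the board and whose
distance from $\Gamma$ is at least their side. The maximal ones, together
with the unit squares that they leave uncovered, tile the board. Call
these the {\em pieces}. We regard a unit square as having level $0$, and
survey it by reading its corners.

Read $\ell$. Then survey any piece that contains a cell known to be joined
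to $\ell$ by a blue path, and repeat until there is no new such piece. A
blue path from $\ell$ to the boundary of the board splits into subpaths,
each joining two boundary cells of one piece. By induction along the path,
all these pieces are surveyed, and their diagrams exhibit the connection.
Every winning chain for Blue meets $\ell$, so we learn who has won.

Fix $\ell$ and a cell $v$. Let $D$ be one plus the distance from $v$ to
$\ell$, let $d$ be one plus its distance to the boundary of the board, and
let $t=\min(d,D)$. A piece of level $j$ that contains $v$ satisfies
$K^j\le t\le3K^{j+1}$, so only boundedly many levels are possible. The
position of $v$ relative to the boxes of each level is uniform. So the
probability that surveying all the boxes of level $j\ge1$ that contain $v$
would read $v$ is at most $N_j/K^{2j}$. Hence the probability that
surveying the pieces containing $v$ would read $v$ is $O(t^{-1/4-c})$.

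If $D\le100d$, this is $O(D^{-1/4-c})$. If $D>100d$, those pieces are
surveyed only if a blue path in the board crosses the half-annulus of
radii $10d$ and $D/2$ about the boundary point nearest to $v$. This event
is independent of the translation and of the colors in those pieces. By
{\bf (A)}, its probability is $O((d/D)^{0.3})$. Since $1/4+c\le0.3$, the
product is again $O(D^{-1/4-c})$.

Averaging over $\ell$ gives $O(L^{-1/4-c})$. Summing over $v$, and then
fixing the best choice of $\ell$ and of the translation, gives a schedule
with $\E\tau=O(L^{7/4-c})$.
\qed

\section{Other Interpretations}

Theorem~\ref{main} can be read without any reference to a game. The
crossing event of critical site percolation on the triangular lattice is a
Boolean function of $(L+1)^2$ bits, and a schedule is a decision tree for
it. The theorem lowers the exponent of its average-case decision tree
complexity below $7/4$. It also shows that the least possible
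{\em revealment}, in the sense of \cite{SS}, decays faster than
$L^{-1/4}$ by a power of $L$.

There is also a reading in terms of bets, along the lines of the World
Series problem that \cite{LLPU} attributes to Noam Elkies. A gambler has
half a dollar, and wants to end with a dollar or with nothing according to
who wins a randomly colored board. She may make only even-odds bets on
single cells, each cell being uncovered once she has bet on it. Under any
schedule she succeeds by keeping her fortune equal to the conditional
probability that her side wins. By Theorem~\ref{main}, she needs only
$O(L^{7/4-c})$ bets on average.

\section{Free Choice of the Cell}\label{free}

We have not computed $c$, and the value that the proof would give is very
small. The best exponent for a schedule is at least $3/2$ and, as we have
shown, less than $7/4$. We do not know what it is.

In Richman's original rules no lot is announced, and the winner of the bid
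may take any cell. Optimal play then follows one particular schedule,
which always names a cell most likely to be pivotal \cite{PSSW}. The
simulations suggest that this schedule is faster than the exploration
path. Theorem~\ref{main} proves that some schedule is faster, as that
prediction requires, but it gives no bound for the schedule of optimal
play. To our knowledge it is still open whether that game ends after
$o(L^2)$ moves on average.

\end{document}
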